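\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath}

\def\R{{\mathbb R}}
\def\HH{{\mathcal H}}
\def\CC{{\mathcal C}}
\def\e{\varepsilon}
\def\f{\varphi}
\def\T{\Theta}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The maximum principle for Riesz transforms]
{The maximum principle for Riesz transforms\\ of codimension slightly greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\ge3$ the maximum principle for the $s$-Riesz transform of a positive measure holds for all $s$ in an interval $(d-1-b_0,d-1)$. The best constant equals $1$ for $s=d-1$, but on this interval it is comparable to $1/(d-1-s)$. For the same $s$ there are no nonzero reflectionless measures with growth $r^s$, which answers a question of Jaye and Nazarov in this range. As applications we obtain an estimate of Wolff type and the vanishing of the Riesz capacity of sets of finite $s$-dimensional measure.
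\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$ and $0<s<d$. By a measure we mean a nonnegative Radon measure in $\R^d$. Put
$$
K^s(x)=\frac{x}{|x|^{s+1}},\qquad R^s_\mu(x)=\int K^s(x-y)\,d\mu(y).
$$
Denote by $\CC(d,s)\in[1,\infty]$ the least constant such that
\begin{equation}\label{f11}
\sup_{x\in\R^d}|R^s_\mu(x)|\le \CC(d,s)\sup_{x\in\supp\mu}|R^s_\mu(x)|
\end{equation}
for all measures $\mu$ with compact support and continuous density. The maximum principle conjecture \cite[Conjecture 1.1]{EN} asserts that $\CC(d,s)$ is always finite.

For $s=d-1$ the field $R^s_\mu$ is harmonic outside the support, so $\CC(d,d-1)=1$. For $d-1<s<d$ and smooth densities, \eqref{f11} was obtained by Eiderman, Nazarov and Volberg \cite{ENV} from the maximum principle for the fractional Laplacian. Eiderman and Nazarov \cite{EN} proved the conjecture for $0<s<1$, using a curvature argument of Prat and Tolsa \cite{PT}, and for radial measures. They also showed that \eqref{f11} can fail for signed measures, and that for every $s<d-1$ it fails for a single component of $R^s_\mu$. So below $d-1$ it is not a consequence of a scalar maximum principle.

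The conjecture comes from the problem of estimating Riesz transforms from below. For non-integer $s$ one expects the norm of the Riesz operator in $L^2(\mu)$ to control a Wolff potential of $\mu$. Mateu, Prat and Verdera \cite{MPV} proved this for $0<s<1$. Jaye, Nazarov, Reguera and Tolsa \cite{JNRT} proved it for $d-1<s<d$, and their proof rests on the maximum principle. For Cantor sets the estimate is known for all $s$, by the work of Mateu and Tolsa \cite{MT}, Tolsa \cite{T1}, and Eiderman and Volberg \cite{EV}. For integer $s$, the David--Semmes problem in higher codimension has recently been solved without a maximum principle \cite{OA}, but that argument uses Ahlfors--David regularity. Jaye and Nazarov \cite{JN2} reduced a weaker Wolff estimate for general measures to the non-existence of reflectionless measures. They asked whether such measures exist for non-integer $s$, and showed that they do not for $d-1<s<d$.

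We know of no result in the literature that settles \eqref{f11}, or the question of Jaye and Nazarov, for any $s\in(1,d-1)$. Here we settle both on an interval immediately below $d-1$, in every dimension, and find the order of the best constant there. This falls short of the full conjectures. We do not treat the rest of the range $1<s<d-1$, and the length of our interval comes from a compactness argument and is not explicit.

Passing to the limit $s\to d-1$ is not enough by itself, since hyperplanes are reflectionless for $s=d-1$. The proof therefore goes one order further. Near a point where $|R^s_\mu|$ is almost maximal, a counterexample has to look like a hyperplane. The amount by which the field falls short of its maximum satisfies an equation in double divergence form with nonnegative coefficients, and this gives a bound of order $d-1-s$ for it. Dividing by $d-1-s$, we obtain in the limit a harmonic majorant of $\log|x_1|$ in $\R^d$. No such majorant exists.

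Below, $c$ and $C$ are positive constants depending only on $d$, unless a subscript shows a further dependence. We write $x=(x_1,x')$, and a prime on a vector or a differential operator refers to the last $d-1$ coordinates. Open balls are denoted by $B(x,r)$. The heat kernel is $p_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, and $P_tf=p_t*f$.

\section{Main results}

Except in Theorem \ref{th22} and its proof,
$$
b=d-1-s\in[0,\tfrac14],\qquad k=a_bK^s,\qquad
a_b=\frac{\Gamma((d-b)/2)}{2^{1+b}\pi^{d/2}\,\Gamma(1+b/2)} .
$$
The factor $a_b$ lies between two positive constants and serves only to simplify formulas. Set
$$
\T(\mu)=\sup_{x\in\R^d,\ r>0}\frac{\mu(B(x,r))}{r^s}.
$$
Fix a continuous function $\chi$ that vanishes near the origin and equals $1$ near infinity. If $\T(\mu)<\infty$, we call any field
\begin{equation}\label{f21}
F(x)=v+\int\bigl[k(x-y)-\chi(y)k(-y)\bigr]\,d\mu(y),\qquad v\in\R^d,
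\end{equation}
a \emph{transform} of $\mu$. It is locally integrable, and its averages over $B(0,R)$ grow at most like $\log R$. When $\mu$ has compact support, $a_bR^s_\mu$ is one of its transforms.

We measure the size of $F$ on the support by $\|F\|_\mu$, the least $\e\in[0,\infty]$ such that
$$
\limsup_{t\to0}\Bigl|\int X\cdot P_tF\,d\mu\Bigr|\le\e\int|X|\,d\mu
$$
for all compactly supported Lipschitz vector fields $X$. If $F$ is continuous, then $\|F\|_\mu\le\sup_{\supp\mu}|F|$. The symbol $\|F\|_\infty$ stands for the essential supremum of $|F|$ with respect to Lebesgue measure.

\begin{theorem}\label{th21}
There are $b_0\in(0,\frac14)$ and $C$, depending only on $d$, with the following property. Let $0<b<b_0$, let $\mu\ne0$ be a measure with $\T(\mu)<\infty$, and let $F$ be a transform of $\mu$. Then
\begin{equation}\label{f22}
\|F\|_\infty+\T(\mu)\le\frac Cb\,\|F\|_\mu .
\end{equation}
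\end{theorem}

The growth of $\mu$ is assumed only qualitatively, and the bound for it is part of the conclusion. Some such assumption is needed: the Riesz transform of the Hausdorff measure on a $(d-2)$-plane is unbounded, although it vanishes on the plane by symmetry. Theorem \ref{th21} is proved in Section 6, after the preparations of Sections 3--5.

The next theorem, proved in Section 7, shows that the factor $1/b$ has the right order.

\begin{theorem}\label{th22}
For $d-1-b_0<s<d-1$,
\begin{equation}\label{f23}
\frac{c}{d-1-s}\le\CC(d,s)\le\frac{C}{d-1-s}.
\end{equation}
Moreover, for every integer $n\in[2,d-1]$ and every $s\in[n-\frac14,n)$ we have $\CC(d,s)\ge c/(n-s)$.
\end{theorem}

Thus the maximum principle survives when $s$ drops below $d-1$, but the best constant is discontinuous at $d-1$.

Following \cite{JN1,JN2}, a measure $\mu$ with $\T(\mu)<\infty$ is called \emph{reflectionless} if
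\begin{multline}\label{f24}
\frac12\int_B\int_BK^s(x-y)\bigl(f(x)-f(y)\bigr)\,d\mu(x)\,d\mu(y)\\
+\int_{\R^d\setminus B}\int_Bf(x)\bigl(K^s(x-y)-K^s(-y)\bigr)\,d\mu(x)\,d\mu(y)=0
\end{multline}
for every compactly supported Lipschitz function $f$ with $\int f\,d\mu=0$. Here $B$ is any ball centered at the origin such that $\supp f\subset\frac12B$.

\begin{corollary}\label{co23}
If $d-1-b_0<s<d-1$, then the only reflectionless measure with $\T(\mu)<\infty$ is $\mu=0$.
\end{corollary}

This answers \cite[Question 1.2(a)]{JN2} for these $s$. To state its consequences, let
$$
\mathbb W_p\mu(x)=\int_0^\infty\Bigl(\frac{\mu(B(x,r))}{r^s}\Bigr)^p\frac{dr}r ,
$$
and let $\gamma_{s,+}(E)$ be the supremum of $\mu(E)$ over measures $\mu$ on the compact set $E$ with $\|R^s_\mu\|_\infty\le1$.

\begin{corollary}\label{co24}
Let $d-1-b_0<s<d-1$. There is $p=p(d,s)<\infty$ such that, whenever $\T(\mu)\le1$ and the $s$-Riesz operator is bounded on $L^2(\mu)$,
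\begin{equation}\label{f25}
\int_Q\mathbb W_p(\mu|_Q)\,d\mu\le M\mu(Q)\quad\text{for all cubes }Q,
\end{equation}
with $M$ depending only on $d$, $s$ and the norm of the operator. In particular, $\gamma_{s,+}(E)=0$ for every compact set $E$ with $\HH^s(E)<\infty$.
\end{corollary}

The last statement carries the theorem of \cite{ENV} across the threshold $s=d-1$. We do not obtain the conjectured exponent $p=2$. Both corollaries are derived in Section 8.

Some of our tools are borrowed. The idea of examining a point where the transform is maximal is due to Jaye and Nazarov \cite{JN1,JN2}, and Lemma \ref{le34} is a version of their Collapse Lemma. Lemma \ref{le32} is an inequality of Cotlar type, as in \cite{NTV} and \cite{EN}. We prove these lemmas because we need them uniformly in $s$. For $s=d-1$, the stress tensor of Section 4 is the standard way of saying that a measure exerts no force on itself; see \cite{SS,R} for the planar case.

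\section{Regularized transforms and limits of measures}

Every transform $F$ of $\mu$ is curl-free. If $b=0$, then $\Div F=\mu$. If $b>0$, then
\begin{equation}\label{f31}
\Div F=I_b\mu:=a_b\,b\int\frac{d\mu(y)}{|\cdot-y|^{s+1}}
=\frac1{\Gamma(b/2)}\int_0^\infty t^{b/2-1}P_t\mu\,dt,
\end{equation}
and this function is uniformly locally integrable. Outside $\supp\mu$ the field $F$ is smooth and $\Delta F=\nabla\Div F$, so
\begin{equation}\label{f32}
|\Delta F(x)|\le Cb\,\T(\mu)\dist(x,\supp\mu)^{-2}.
\end{equation}
The kernel $g=(\Delta p_1)*k$ is odd. We have $|g(x)|\le C(1+|x|)^{-s-2}$ and $|\nabla(p_1*k)(x)|\le C(1+|x|)^{-s-1}$. By scaling,
\begin{equation}\label{f33}
t\,\partial_tP_tF(x)=t^{-s/2}\int g\Bigl(\frac{x-y}{\sqrt t}\Bigr)\,d\mu(y),
\qquad |\nabla P_tF|\le\frac{C\,\T(\mu)}{\sqrt t}.
\end{equation}

\begin{lemma}\label{le31}
For every compactly supported Lipschitz field $X$, the integral $\int X\cdot P_tF\,d\mu$ has a limit as $t\to0$, and for all $t>0$
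\begin{equation}\label{f34}
\Bigl|\int X\cdot P_tF\,d\mu\Bigr|\le\|F\|_\mu\int|X|\,d\mu
+C\,\T(\mu)\sqrt t\,\Lip(X)\,\mu\{X\ne0\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $g$ is odd, \eqref{f33} gives
$$
\tau\partial_\tau\int X\cdot P_\tau F\,d\mu
=\frac{\tau^{-s/2}}2\iint g\Bigl(\frac{x-y}{\sqrt\tau}\Bigr)\cdot\bigl(X(x)-X(y)\bigr)\,d\mu(x)\,d\mu(y).
$$
The integrand vanishes unless $x$ or $y$ lies in $\{X\ne0\}$. Also
$$
\int\Bigl(1+\frac{|x-y|}{\sqrt\tau}\Bigr)^{-s-2}|x-y|\,d\mu(y)\le C\,\T(\mu)\tau^{(s+1)/2}.
$$
So the right side is at most $C\,\T(\mu)\sqrt\tau\Lip(X)\mu\{X\neq0\}$ in absolute value. Integrate against $d\tau/\tau$ over $(0,t)$.
\end{proof}

\begin{lemma}\label{le32}
We have $\T(\mu)\le C\|F\|_\infty$. If $\mu\ne0$, then $\|F\|_\infty\le\|F\|_\mu+C\,\T(\mu)$.
\end{lemma}

\begin{proof}
Test $\Div F$ against a smooth bump that equals $1$ on $B(x,2r)$ and is supported in $B(x,3r)$. This gives $(\Div F)(B(x,2r))\le C\|F\|_\infty r^{d-1}$, which is the first assertion if $b=0$. If $b>0$, it remains to observe that for $y\in B(x,r)$
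$$
a_b\,b\int_{B(x,2r)}|z-y|^{b-d}\,dz\ge a_b\,b\int_{B(0,r)}|z|^{b-d}\,dz\ge cr^b .
$$

For the second assertion fix $x$ and $r>0$. Let $R$ be the first of the radii $r,2r,4r,\dots$ for which $\mu(B(x,2R))<2^{s+1}\mu(B(x,R))$. It exists because $\mu\ne0$ and $\T(\mu)<\infty$. Then $\mu(B(x,\rho))\le C\,\T(\mu)\rho^{s+1}/R$ for all $\rho\ge r$. By \eqref{f33}, $|t\partial_tP_tF(x)|\le C\,\T(\mu)\sqrt t/R$ for $t\ge r^2$. Hence
$$
|P_{r^2}F(x)-P_{R^2}F(x)|\le C\,\T(\mu).
$$
Let $\f\ge0$ be a function with $\Lip(\f)\le1/R$ that equals $1$ on $B(x,R)$ and vanishes outside $B(x,2R)$. Apply \eqref{f34} with $t=R^2$ and $X=\f u$, where $u$ is an arbitrary unit vector. We have $\mu\{\f\ne0\}\le C\int\f\,d\mu$, and by \eqref{f33} the oscillation of $P_{R^2}F$ on $B(x,2R)$ is at most $C\,\T(\mu)$. Therefore $|P_{R^2}F(x)|\le\|F\|_\mu+C\,\T(\mu)$. Now let $r\to0$.
\end{proof}

We call $(\mu,F)$ an \emph{admissible pair of order $b$} if $F$ is a transform of $\mu$ and $\|F\|_\infty\le1$. The measure is allowed to be zero, and then $F$ is constant. By Lemma \ref{le32}, admissible pairs satisfy $\T(\mu)\le C$. Rotations and the rescalings
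$$
(\mu,F)\mapsto\bigl(r^{-s}\mu(x_0+r\,\cdot),\,F(x_0+r\,\cdot)\bigr)
$$
preserve admissibility and the number $\|F\|_\mu$. We say that pairs $(\mu_j,F_j)$ of orders $b_j$ \emph{converge} to a pair $(\mu,F)$ of order $b$ if $b_j\to b$, $\mu_j\to\mu$ weakly, and $F_j\to F$ in $L^1_{\rm loc}$. In that case $P_tF_j\to P_tF$ and $P_t\mu_j\to P_t\mu$ locally uniformly, for each $t>0$.

\begin{lemma}\label{le33}
Every sequence of admissible pairs has a subsequence converging to an admissible pair. Along it, $\|F\|_\mu\le\liminf\|F_j\|_{\mu_j}$.
\end{lemma}

\begin{proof}
We may assume that $b_j\to b$ and $\mu_j\to\mu$, with $\T(\mu)\le C$. Consider the integral in \eqref{f21} as a function on a fixed ball. Uniformly in $j$, the part of the kernel $k(x-y)$ with $|x-y|<h$ contributes $O(h)$ to its $L^1$ norm, and the region $|y|>T$ contributes $O(1/T)$. Once these parts are removed by continuous cutoffs, the integrals converge uniformly. Hence the full integrals converge in $L^1_{\rm loc}$. The constants $v_j$ are then bounded, and we pass to a subsequence on which they converge. For the last assertion, let $j\to\infty$ in \eqref{f34} with $t$ fixed, and then let $t\to0$.
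\end{proof}

\begin{lemma}\label{le34}
Let admissible pairs $(\mu_j,F_j)$ with $\|F_j\|_{\mu_j}\le\frac14$ converge to $(\mu,F)$. Suppose that on an open set $G$ the field $F$ equals a constant vector $e$ with $|e|\ge\frac34$. Then each compact subset of $G$ is disjoint from $\supp\mu_j$ for all large $j$.
\end{lemma}

\begin{proof}
By covering and rescaling, it suffices to show that $\mu_j(B(0,1))=0$ for large $j$ when $G=B(0,3)$. Since $\Div F=0$ in $G$, we have $\mu(G)=0$. For $i\ge0$ put
$$
u=e/|e|,\qquad B_i=B(0,1+2^{-i}),\qquad m_i=\mu_j(B_i),\qquad \ell_i=\lambda^{i+1},
$$
where $\lambda=\lambda(d)$ is small. We have $u\cdot P_{\lambda^2}F\ge\frac{11}{16}$ on $B_0$. So for large $j$ we have $u\cdot P_{\lambda^2}F_j\ge\frac58$ on $B_0$, and $m_0$ is as small as we wish. We claim that for all $i$
\begin{equation}\label{f35}
u\cdot P_{\ell_i^2}F_j\ge\tfrac12\quad\text{on }B_i .
\end{equation}

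Suppose that \eqref{f35} holds for some $i$. Apply \eqref{f34} with $t=\ell_i^2$ and $X=\f u$, where $\f\ge0$, $\f=1$ on $B_{i+1}$, $\f=0$ outside $B_i$, and $\Lip(\f)\le2^{i+1}$. Since $\|F_j\|_{\mu_j}\le\frac14$, we get
\begin{equation}\label{f36}
m_{i+1}\le C2^i\ell_im_i\le\lambda^{(i+1)/2}m_i .
\end{equation}
Next, split the integral in \eqref{f33} into the parts over $B_i$ and over its complement. On $B_{i+1}$ this yields
\begin{equation}\label{f37}
|P_{\ell_{i+1}^2}F_j-P_{\ell_i^2}F_j|\le C\bigl(m_i\ell_{i+1}^{-d}+4^i\ell_i^2\bigr).
\end{equation}

If \eqref{f35} holds for all indices up to $i$, then \eqref{f36} gives $m_l\le m_0\lambda^{l(l+1)/4}$ for $l\le i$. The sum of the right sides of \eqref{f37} over these indices is at most
$$
Cm_0\sum_{l\ge0}\lambda^{l(l+1)/4-d(l+2)}+C\sum_{l\ge0}4^l\lambda^{2l+2}.
$$
This is less than $\frac18$ if first $\lambda$ and then $m_0$ are small enough. So \eqref{f35} holds for $i+1$, and the claim follows by induction. By \eqref{f36}, $m_i\to0$.
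\end{proof}

\section{The stress tensor}

For an admissible pair put
$$
S=F\otimes F-\tfrac12|F|^2I .
$$
If $X\in C^1_c(\R^d;\R^d)$, we write
$$
J(t)=\int X\cdot F\ P_t\mu\,dx .
$$

\begin{lemma}\label{le41}
Let $(\mu,F)$ be admissible of order $b>0$. Then
\begin{equation}\label{f41}
-\int S:\nabla X\,dx=\frac1{\Gamma(b/2)}\int_0^\infty t^{b/2-1}J(t)\,dt,
\end{equation}
and
\begin{equation}\label{f42}
|J(t)|\le C_X\bigl(\|F\|_\mu+\sqrt t\,\bigr)\ \ (t\le1),\qquad
|J(t)|\le C_X\,t^{-(1+b)/2}\ \ (t\ge1).
\end{equation}
Consequently
\begin{equation}\label{f43}
\Bigl|\int S:\nabla X\,dx\Bigr|\le C_X\bigl(b+\|F\|_\mu\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a smooth curl-free field one has $\Div S=F\Div F$. Apply this to $P_\tau F$ and let $\tau\to0$. Since $P_\tau F\to F$ boundedly almost everywhere and $P_\tau I_b\mu\to I_b\mu$ in $L^1_{\rm loc}$, we get $\Div S=F\,I_b\mu$. Now \eqref{f41} follows from \eqref{f31} and Fubini's theorem.

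The second bound in \eqref{f42} holds because $P_t\mu\le Ct^{(s-d)/2}$. For the first, write $J(t)=\int P_t(X\cdot F)\,d\mu$. For $t\le1$,
\begin{align*}
|P_t(X\cdot F)(y)-X(y)\cdot P_tF(y)|&\le\int p_t(y-x)|X(x)-X(y)|\,dx\\
&\le C_X\sqrt t\,(1+|y|)^{-d}.
\end{align*}
The integral of $(1+|y|)^{-d}$ against $\mu$ is at most $C$, and $\int X\cdot P_tF\,d\mu$ is estimated by \eqref{f34}. Finally, \eqref{f43} follows from \eqref{f41} and \eqref{f42}, because $1/\Gamma(b/2)\le Cb$.
\end{proof}

We call an admissible pair of order $0$ \emph{stationary} if $\|F\|_\mu=0$ and $\Div S=0$. Such pairs satisfy \eqref{f43} with zero on the right. The class of stationary pairs is closed under rescalings and limits. By Lemmas \ref{le33} and \ref{le41}, it contains every limit of pairs with $0<b_j\to0$ and $\|F_j\|_{\mu_j}\to0$.

The main use of the bound $|F|\le1$ is the following. Write $F=(F_1,F')$, let $I'$ be the identity matrix of size $d-1$, and set
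\begin{equation}\label{f44}
q=\tfrac12(1-|F|^2)+|F'|^2,\qquad A=\tfrac12(1-|F|^2)I'+F'\otimes F' .
\end{equation}
The function $q$ vanishes exactly where $F=\pm e_1$, and
\begin{equation}\label{f45}
0\le A\le qI',\qquad |F'|^2\le q\le1-F_1^2\le2(1-F_1).
\end{equation}
In block form,
\begin{equation}\label{f46}
S=\begin{pmatrix}\frac12-q&F_1F'\\ F_1F'&A-\frac12I'\end{pmatrix}.
\end{equation}
For $\Psi\in C^2_c(\R^d)$ and $X=(\partial_1\Psi,-\nabla'\Psi)$, the off-diagonal blocks cancel in $S:\nabla X$, and the constant terms add up to $\frac12\Delta\Psi$. Therefore
\begin{equation}\label{f47}
\int\bigl(q\,\partial_1^2\Psi+A:\nabla'^2\Psi\bigr)\,dx=-\int S:\nabla X\,dx .
\end{equation}
Thus $q$ is controlled by an equation in double divergence form, with nonnegative coefficients, which is nondegenerate in the direction $e_1$. A barrier of Hopf type lets us estimate $q$ on a ball by its values on one side of the ball. Let
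$$
D=\{x:\ 1\le x_1\le2,\ |x'|\le3\}.
$$

\begin{lemma}\label{le42}
Let $(\mu,F)$ be admissible of order $b>0$, or stationary. Then for all $x_0\in\R^d$ and $R>0$,
$$
\int_{B(x_0,R)}q\,dx\le C\int_{x_0+RD}q\,dx+CR^d\bigl(b+\|F\|_\mu\bigr).
$$
\end{lemma}

\begin{proof}
We may assume that $x_0=0$ and $R=1$. Let
$$
\rho=3+x_1-|x'|^2,\qquad N=8(d-1)+2,\qquad \Psi=\zeta(x_1)\,\rho_+^N,
$$
where $\zeta$ is smooth, $\zeta=1$ on $(-\infty,1]$, and $\zeta=0$ on $[2,\infty)$. Then $\Psi\in C^2_c$. Where $x_1<1$ and $\rho>0$ we have $\rho\le4$, so that
$$
\partial_1^2\Psi=N(N-1)\rho^{N-2},\qquad \nabla'^2\Psi\ge-2N\rho^{N-1}I'\ge-8N\rho^{N-2}I' .
$$
By \eqref{f45}, the integrand on the left of \eqref{f47} is at least $N\rho_+^{N-2}q$ in the half-space $\{x_1<1\}$. In particular it is nonnegative there, and at least $q$ on $B(0,1)$. In $\{x_1\ge1\}$ it vanishes outside $D$ and is bounded by $Cq$ in absolute value. It remains to apply \eqref{f43}.
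\end{proof}

\section{The limiting case $s=d-1$}

We do not need to describe all stationary pairs, only those for which $|F|$ attains its maximum outside the support.

\begin{lemma}\label{le51}
Let $(\mu,F)$ be stationary, and suppose that $F=e_1$ on some ball. Then either $F\equiv e_1$, or $F=\sgn(x_1-a)\,e_1$ for some $a\in\R$.
\end{lemma}

\begin{proof}
If $\mu=0$, then $F$ is constant, so assume that $\mu\ne0$. The ball does not meet $\supp\mu$. Let $\Omega$ be the component of $\R^d\setminus\supp\mu$ containing it. Since $F$ is harmonic in $\Omega$, we have $F=e_1$ in all of $\Omega$.

Take $x\in\Omega$ and a nearest point $y\in\partial\Omega$, and put $\nu=(x-y)/|x-y|$. We claim that $\nu=e_1$. Rescale the pair at $y$ with radii tending to zero, and let $(\tilde\mu,\tilde F)$ be a limit. It is stationary, and $\tilde F=e_1$ in the half-space $\{z\cdot\nu>0\}$. Since $y\in\supp\mu$, Lemma \ref{le34} shows that $\tilde F\not\equiv e_1$.

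Write $\tilde F-e_1=\nabla U$, where $U=0$ in that half-space. The function $U$ is Lipschitz and subharmonic, and it is not identically zero. By the maximum principle it is positive somewhere. Put $h(z)=\max(-z\cdot\nu,0)$. Then
$$
\kappa=\sup_{h(z)>0}\frac{U(z)}{h(z)}\in(0,2].
$$
Choose points $z_m$ with $U(z_m)/h(z_m)\to\kappa$, and rescale at $z_m+h(z_m)\nu$ with radius $h(z_m)$. A subsequence converges to a stationary pair whose field is $e_1+\nabla U_\infty$. Here $U_\infty$ is subharmonic, vanishes where $h=0$, satisfies $U_\infty\le\kappa h$, and equals $\kappa$ at the point $-\nu$. The strong maximum principle in $\{h>0\}$ gives $U_\infty=\kappa h$.

So the field of this pair equals $e_1$ on one side of the hyperplane $\nu^\perp$ and $e_1-\kappa\nu$ on the other, and its measure is $\kappa\HH^{d-1}|_{\nu^\perp}$. On the hyperplane, every heat regularization of the field equals $e_1-\frac\kappa2\nu$. Stationarity forces this vector to vanish. Hence $\nu=e_1$, as claimed.

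It follows that the gradient of $\dist(\cdot,\partial\Omega)$ equals $e_1$ almost everywhere in $\Omega$. As $\Omega$ is connected, this distance equals $x_1-a$ for some $a$. Then $\Omega\subset\{x_1>a\}$ and $\partial\Omega\subset\{x_1=a\}$, so $\Omega=\{x_1>a\}$.

In particular $q=0$ in $\{x_1>a\}$. Lemma \ref{le42} with $x_0=ae_1$ and arbitrary $R$ shows that $q=0$ almost everywhere, that is, $F=\pm e_1$. Since $F$ is curl-free, it depends only on $x_1$. Since $\Div F\ge0$, the function $F_1$ is nondecreasing. Finally $\partial\Omega\subset\supp\mu$, so the jump of $F_1$ occurs at $a$.
\end{proof}

\section{Proof of Theorem \ref{th21}}

We may assume that $\|F\|_\mu<\infty$. By Lemma \ref{le32}, we then have $0<\|F\|_\infty<\infty$, and it suffices to estimate $\|F\|_\infty$. If the theorem is false, there are admissible pairs $(\mu_j,F_j)$ of orders $b_j>0$ such that
\begin{equation}\label{f61}
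\mu_j\ne0,\qquad \|F_j\|_\infty=1,\qquad b_j\to0,\qquad \|F_j\|_{\mu_j}=o(b_j).
\end{equation}
We attach the index $j$ to the objects $S,q,A,J$ associated with these pairs, and we pass to subsequences without mention.

\medskip
{\bf Step 1. The choice of location and scale.} Let $x^j$ be a Lebesgue point of $F_j$ with $|F_j(x^j)|\ge1-b_j$. For fixed large $j$, the rescalings of $F_j$ at $x^j$ with radii tending to zero converge to the constant $F_j(x^j)$. By Lemma \ref{le34}, $x^j\notin\supp\mu_j$. After rescaling and rotating, we may assume that
$$
x^j=0,\qquad \dist(0,\supp\mu_j)=1,\qquad F_{j,1}(0)\ge1-b_j .
$$

The function $u_j=1-F_{j,1}$ is nonnegative, and its Laplacian is bounded by \eqref{f32}. Harnack's inequality with a right-hand side gives
\begin{equation}\label{f62}
\sup_{B(x,r/4)}u_j\le C\bigl(u_j(x)+b_j\bigr)\quad\text{whenever }B(x,r)\cap\supp\mu_j=\varnothing .
\end{equation}
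Let $(\mu,F)$ be a limit of our pairs. It is stationary, and $F=e_1$ on $B(0,\frac14)$ by \eqref{f62}. Since $\supp\mu_j$ meets the closed unit ball, Lemma \ref{le34} excludes the case $F\equiv e_1$. By Lemma \ref{le51}, $F=\sgn(x_1-a)e_1$ with $a<0$. After a fixed translation we have
\begin{equation}\label{f63}
F=\sgn(x_1)\,e_1,\qquad \mu=2\HH^{d-1}|_{\{x_1=0\}},
\end{equation}
and $u_j\le b_j$ at a fixed point of the half-space $\{x_1>0\}$.

\medskip
{\bf Step 2. A bound of order $b_j$.} By Lemma \ref{le34}, every compact subset of $\{x_1\ne0\}$ is disjoint from $\supp\mu_j$ for large $j$. Applying \eqref{f62} along chains of balls, we see that $u_j=O(b_j)$ uniformly on each compact subset of $\{x_1>0\}$. By \eqref{f45}, the same is true of $q_j$. Now Lemma \ref{le42} and \eqref{f61} give
\begin{equation}\label{f64}
\limsup_{j\to\infty}\frac1{b_j}\int_{B(0,R)}q_j\,dx<\infty\quad\text{for every }R .
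\end{equation}
Hence $q_j/b_j$ converges weakly to a measure $Q$, and $A_j/b_j$ converges weakly to a matrix-valued measure $\bar A$ with $0\le\bar A\le QI'$.

\medskip
{\bf Step 3. The tangential part of the field.} By \eqref{f45} and \eqref{f64}, the fields $w_j=F_j'/\sqrt{b_j}$ are bounded in $L^2_{\rm loc}(\R^d)$. By \eqref{f32}, $\Delta w_j\to0$ locally uniformly in $\{x_1\ne0\}$. So $w_j$ converges locally uniformly in $\{x_1\ne0\}$, and the $L^2$ bound shows that it converges in $L^1_{\rm loc}(\R^d)$. Write the limit as $\sgn(x_1)\,w$. Since $F_{j,1}\to\sgn x_1$ in $L^2_{\rm loc}$, we have $F_{j,1}w_j\to w$ in $L^1_{\rm loc}(\R^d)$.

Divide \eqref{f43} by $\sqrt{b_j}$. The diagonal blocks of \eqref{f46} differ from constants by $O(b_j)$ in $L^1_{\rm loc}$, so in the limit only the off-diagonal blocks remain:
$$
\int w\cdot(\nabla'X_1+\partial_1X')\,dx=0\quad\text{for all }X\in C^1_c .
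$$
Thus $\partial_1w=0$ and $\Div' w=0$ in $\R^d$. Moreover $\partial_iw_l=\partial_lw_i$ for $i,l\ge2$, since the fields $F_j$ are curl-free. So $w=w(x')$ is the gradient of a harmonic function of $x'$. In particular,
\begin{equation}\label{f65}
\sum_{i,l\ge2}\partial_i\partial_l(w_iw_l)=\sum_{i,l\ge2}\partial_i(w_l\,\partial_iw_l)=\tfrac12\Delta|w|^2 .
\end{equation}

\medskip
{\bf Step 4. The limiting equation.} Let $\Psi\in C^\infty_c(\R^d)$ and $X=(\partial_1\Psi,-\nabla'\Psi)$. By \eqref{f47} and \eqref{f41},
$$
\frac1{b_j}\int\bigl(q_j\partial_1^2\Psi+A_j:\nabla'^2\Psi\bigr)\,dx
=\frac1{b_j\Gamma(b_j/2)}\int_0^\infty t^{b_j/2-1}J_j(t)\,dt .
$$
Here $b_j\Gamma(b_j/2)\to2$, and $J_j(t)\to J(t)$ for each $t$, where $J$ corresponds to the pair \eqref{f63}. By \eqref{f42}, the part of the integral over $0<t<t_0\le1$ is at most $C_X(\|F_j\|_{\mu_j}/b_j+\sqrt{t_0})$, and dominated convergence applies on $(t_0,\infty)$. In view of \eqref{f61}, the right side tends to $\frac12\int_0^\infty J(t)\,dt/t$.

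For the pair \eqref{f63} we have $P_t\mu(x)=(\pi t)^{-1/2}e^{-x_1^2/4t}$, and therefore $\frac12\int_0^\infty P_t\mu\,dt/t=1/|x_1|$. It follows that
\begin{align*}
\frac12\int_0^\infty J(t)\,\frac{dt}t
&=\int_{x_1>0}\frac{\partial_1\Psi(x_1,x')-\partial_1\Psi(-x_1,x')}{x_1}\,dx\\
&=-\int\partial_1^2\Psi\,\log|x_1|\,dx .
\end{align*}
We have proved that
\begin{equation}\label{f66}
\int\partial_1^2\Psi\,dQ+\int\nabla'^2\Psi:d\bar A=-\int\partial_1^2\Psi\,\log|x_1|\,dx .
\end{equation}

The measure $Q$ does not charge the hyperplane $\{x_1=0\}$. To see this, take $\Psi=h^2\eta(x_1/h)\psi(x')$ in \eqref{f66}, where $\eta$ and $\psi$ are smooth and compactly supported and $\eta''(0)=1$. As $h\to0$, the first term tends to $\int_{\{x_1=0\}}\psi\,dQ$, while the other two tend to zero. Since $0\le\bar A\le QI'$, the measure $\bar A$ does not charge the hyperplane either.

Away from the hyperplane, $w_j\otimes w_j\to w\otimes w$ locally uniformly. So \eqref{f44} and \eqref{f45} give, as relations between measures on all of $\R^d$,
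$$
\bar A=(Q-|w|^2)I'+w\otimes w,\qquad Q\ge|w|^2 .
$$
Substitute this into \eqref{f66} and use \eqref{f65}. Since $w$ does not depend on $x_1$ and $\log|x_1|$ does not depend on $x'$, the result is
$$
\Delta\bigl(Q-\tfrac12|w|^2+\log|x_1|\bigr)=0\quad\text{in }\R^d .
$$
By Weyl's lemma, the expression in parentheses is a harmonic function $H$ in $\R^d$. As $Q\ge|w|^2$, we have $H\ge\log|x_1|$. Averaging over $B(0,R)$ gives $H(0)\ge\log R-C$ for every $R$. This contradiction proves Theorem \ref{th21}. \qed

\section{Proof of Theorem \ref{th22}}

A measure with compact support and continuous density has $\T(\mu)<\infty$, and $a_bR^s_\mu$ is a continuous transform of it. So the upper bound in \eqref{f23} follows from Theorem \ref{th21}.

For the lower bounds, let $2\le n\le d-1$ and $s=n-\beta$, where $0<\beta\le\frac14$. Write the points of $\R^d$ as $(z,y)\in\R^{d-n}\times\R^n$. Let $\zeta$ be a smooth radial function on $\R^n$ such that $0\le\zeta\le1$, $\zeta(y)=1$ for $|y|\le1$, and $\zeta(y)=0$ for $|y|\ge2$. Choose $L\ge1$ with $L^{-\beta}\le\beta$. Let $\sigma$ be the measure on the plane $\{z=0\}$ with density
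$$
\rho(y)=\zeta(y/L)\,(1+|y|^2)^{-\beta}.
$$
For $z\ne0$, the components of $R^s_\sigma(z,y)$ normal and tangent to the plane are
$$
z\int_{\R^n}\frac{\rho(\xi)\,d\xi}{(|z|^2+|y-\xi|^2)^{(s+1)/2}}
\quad\text{and}\quad
-\frac1{s-1}\int_{\R^n}\frac{\nabla\rho(\xi)\,d\xi}{(|z|^2+|y-\xi|^2)^{(s-1)/2}} .
$$
The first is at most $C|z|^\beta$ in length, and the second is continuous in $\R^d$. Thus $R^s_\sigma$ extends continuously to the plane, with zero normal component there. At points with $|z|=1$ and $y=0$, the normal component has length at least $c$.

We now estimate the tangential component on the plane. Write $\nabla\rho=h_1+h_2$, where $h_2$ contains the derivative of the cutoff. Then $|h_2|\le CL^{-1-2\beta}$, and $h_2$ is supported in $\{|\xi|\le2L\}$. Its contribution is at most
$$
CL^{-1-2\beta}L^{n+1-s}=CL^{-\beta}\le C\beta .
$$
The field $h_1$ is odd, and $|h_1(\xi)|\le2\beta|\xi|^{-1-\beta}$. Its contribution is therefore at most
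$$
C\beta\int_{\R^n}\bigl|\,|y-\xi|^{1-s}-|y+\xi|^{1-s}\bigr|\,\frac{d\xi}{|\xi|^{1+\beta}} .
$$
This integral is homogeneous of degree $0$ in $y$. For $|y|=1$, the integrand is $O(|\xi|^{-\beta})$ near the origin, $O(|\xi\mp y|^{1-s})$ near $\pm y$, and $O(|\xi|^{-n-1})$ at infinity. So the integral is bounded uniformly in $\beta$. We conclude that $|R^s_\sigma|\le C\beta$ on the plane.

Finally, let $\mu$ be the convolution of $\sigma$ with a smooth probability density supported in $B(0,\delta)$. As $\delta\to0$, the field $R^s_\mu$ converges to $R^s_\sigma$ locally uniformly, and $\supp\mu$ shrinks to $\supp\sigma$. For small $\delta$ we get
$$
\sup_{\supp\mu}|R^s_\mu|\le C\beta,\qquad\sup_{\R^d}|R^s_\mu|\ge c .
$$
Hence $\CC(d,s)\ge c/\beta$. The case $n=d-1$ is the lower bound in \eqref{f23}. \qed

\section{Applications}

\begin{proof}[Proof of Corollary \ref{co23}]
Suppose that $\mu\ne0$ is reflectionless, and let $F$ be any transform of $\mu$. By Lemma \ref{le31}, the limit
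$$
\Lambda(f)=\lim_{t\to0}\int f\,P_tF\,d\mu\in\R^d
$$
exists for every compactly supported Lipschitz function $f$. The kernels $P_tk$ are odd and converge pointwise to $k$ away from the origin. They satisfy $|P_tk(x)|\le C|x|^{-s}$ and $|\nabla P_tk(x)|\le C|x|^{-s-1}$. If $\int f\,d\mu=0$, antisymmetrization on $B\times B$ and dominated convergence show that $\Lambda(f)$ equals $a_b$ times the left side of \eqref{f24}, which is zero.

Consequently there is a vector $v$ such that $\Lambda(f)=v\int f\,d\mu$ for all $f$. Then $F-v$ is a transform of $\mu$ with $\|F-v\|_\mu=0$. By \eqref{f22}, $\T(\mu)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co24}]
Jaye and Nazarov \cite[Proposition 3.2]{JN2} proved the following for every $s\in(0,d)$: if zero is the only reflectionless measure with $\T(\mu)<\infty$, then there is $p<\infty$ such that \eqref{f25} holds for all measures with $\T(\mu)\le1$ whose Riesz operator is bounded on $L^2(\mu)$. So \eqref{f25} follows from Corollary \ref{co23}.

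Suppose that $\HH^s(E)<\infty$ and $\gamma_{s,+}(E)>0$. Then $E$ carries a nonzero measure $\mu$ with $\T(\mu)\le1$ whose Riesz operator is bounded on $L^2(\mu)$; see \cite[Chapter 5]{V} or \cite[Section 6]{EV}. Since $\HH^s(E)<\infty$, the comparison theorem for upper densities \cite[Theorem 6.9]{M} gives $\limsup_{r\to0}r^{-s}\mu(B(x,r))>0$ for $\mu$-almost every $x$. At every such point $\mathbb W_p\mu(x)=\infty$. This contradicts \eqref{f25} for a cube containing $E$.
\end{proof}

\end{document}
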